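\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[most]{tcolorbox}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\RS}{\mathsf{RS}}
\newcommand{\ORS}{\mathsf{ORS}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{open}{Open Problem}
\newtcolorbox{graytbox}{colback=black!6,colframe=black,arc=0pt,boxrule=1pt}
\newtcolorbox{whitetbox}{colback=white,colframe=black,arc=0pt,boxrule=1pt}

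\title{Beating Greedy Matching in One Pass Requires $n^{1+\Omega(1)}$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy algorithm finds a $1/2$-approximate maximum matching in one pass over the
edges of an $n$-vertex graph, with $O(n\log n)$ bits of memory. Assadi, Jiang, and Xiang
[2026] recently proved that every better constant ratio needs
$n^{1+\Omega(1/\log\log n)}$ bits. This leaves open whether greedy can be beaten in
almost linear space.

We prove that it cannot. For every fixed $\epsilon>0$ there is $\delta>0$ such that every
randomized single-pass $(1/2+\epsilon)$-approximation algorithm uses
\[
  \Omega(n^{1+\delta})
\]
bits, even on bipartite graphs.

The proof rests on a construction of extended Ruzsa--Szemer\'edi graphs with polynomially
many groups of linear-size matchings. In particular, for every $c<1/4$ there are graphs
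that decompose into $n^{\Omega(1)}$ induced matchings of size $cn$, compared with
$n^{\Omega(1/\log\log n)}$ in the constructions that go back to Fischer et al.\
[STOC'02]. Hence the sparsity hypothesis on ordered Ruzsa--Szemer\'edi graphs raised by
Behnezhad and Ghafari [FOCS'24], under which fully dynamic $(1-\epsilon)$-approximate
matching has update time $n^{o(1)}$, is false.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

In the \emph{single-pass streaming} version of the maximum matching problem, the edges of
an $n$-vertex graph arrive once, in adversarial order. When the stream ends, the
algorithm has to output a large matching of the graph. The question is how much memory a
given approximation ratio requires.

\paragraph{Background on Streaming Matching:}
Keeping a maximal matching gives ratio $1/2$ with $O(n\log n)$ bits \cite{FKMSZ}. A better
constant is known only with barely subquadratic space \cite{ABKL}. Lower bounds against
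near-linear space were proved for ratios above $2/3$ \cite{GKK}, above $1-1/e$
\cite{Kap13}, above $0.591$ \cite{Kap21}, and above $0.559$ \cite{AJX1}. Assadi, Jiang,
and Xiang \cite{AJX2} then reached every constant above $1/2$. The ratio improved at each
step, but the space bound remained $n^{1+\Omega(1/\log\log n)}$, because all of these
proofs rely on one construction of Fischer et al.\ \cite{FLNRRS}.

\begin{open}\label{open:main}
Is there a fixed $\epsilon>0$ and a single-pass $(1/2+\epsilon)$-approximation algorithm
for maximum matching that uses $n^{1+o(1)}$ space?
\end{open}

The same construction matters for dynamic algorithms. Let $\RS_n(r)$ be the largest $t$
such that some $n$-vertex graph is an edge-disjoint union of $t$ induced matchings of size
$r$; these are the Ruzsa--Szemer\'edi (RS) graphs \cite{RS}. Behnezhad and Ghafari
\cite{BG} defined the ordered variant $\ORS_n(r)\ge\RS_n(r)$, where a matching only has to
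be induced in its union with the earlier ones. They bounded the update time of fully
dynamic $(1-\epsilon)$-approximate matching in terms of $\ORS_n(\Theta_\epsilon(n))$, and
raised the possibility that this quantity is $n^{o(1)}$. By the later work of Assadi,
Khanna, and Kiss \cite{AKK}, that would give update time $n^{o(1)}$.

\subsection{Our Contributions}

\paragraph{Contribution 1: Streaming Matching.}
We answer Open Problem~\ref{open:main} in the negative.

\begin{graytbox}
\begin{theorem}\label{thm:stream}
For every fixed $\epsilon>0$ there is $\delta>0$ with the following property. Any
randomized single-pass algorithm that outputs, with probability at least $2/3$, a
$(1/2+\epsilon)$-approximate maximum matching of an $n$-vertex bipartite graph uses
$\Omega(n^{1+\delta})$ bits of memory.
\end{theorem}
\end{graytbox}

\paragraph{Contribution 2: Lower Bounding ERS, RS, and ORS.}
The framework of \cite{AJX1} needs graphs with more structure than RS graphs. We restate
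their definition in terms of labels.

\begin{definition}[Extended Ruzsa--Szemer\'edi Graphs \cite{AJX1}]\label{def:ers}
A $(C,r,t)$-ERS graph is a bipartite graph on sides $X,Y$ with labelings
$\lambda_1,\dots,\lambda_t:X\cup Y\to[C]\cup\{\bot\}$. Its edges are partitioned into
matchings $M^i_{a,b}$ of size $r$, for $i\in[t]$ and $a,b\in[C]$, such that:
\begin{enumerate}[label=(E\arabic*)]
\item every edge $(x,y)\in M^i_{a,b}$ has $\lambda_i(x)=a$ and $\lambda_i(y)=b$;
\item if $j\ne i$ and $(x,y)\in M^j_{a,b}$, then $\lambda_i(x)=\lambda_i(y)$ or one of
these two labels is $\bot$.
\end{enumerate}
\end{definition}

In \cite{AJX1} these graphs are built with $r$ close to $n/C$ and
$t=n^{\Omega(1/\log\log n)}$. Most of this paper is devoted to making $t$ polynomial.

\begin{graytbox}
\begin{theorem}\label{thm:ers}
For every $C\ge2$ and $\alpha>0$ there is $\delta>0$ such that, for all large $n$, there
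is a $(C,r,t)$-ERS graph with $n$ vertices on each side, $r\ge(1-\alpha)n/C$, and
$t\ge n^{\delta}$.
\end{theorem}
\end{graytbox}

Take $C=2$ and keep only the matchings $M^i_{1,2}$. Each of them is induced by (E2), which
gives the following.

\begin{corollary}\label{cor:rs}
For every fixed $c<1/4$, we have $\ORS_n(cn)\ge\RS_n(cn)\ge n^{\Omega_c(1)}$.
\end{corollary}

The constant $1/4$ is best possible, as both quantities are bounded for fixed $c>1/4$
\cite{FHS,BG}.

\subsection{Perspective: What Remains Open}

Our exponents are very small, and they tend to zero as the ratio approaches $1/2$. We do
not determine the space needed to beat greedy. In particular, we could not settle the
following question.

\begin{open}
Does a single-pass $(1/2+\epsilon)$-approximation require $n^{2-o(1)}$ space?
\end{open}

Corollary~\ref{cor:rs} shows that an update-time bound of the form
$n^{o(1)}\cdot\ORS_n(cn)$ with $c<1/4$ is polynomial in $n$. It is not a lower bound for
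dynamic algorithms in general.

\subsection{Connections and Recent Developments}

\paragraph{Connection to Blueprints:}
The passage from ERS graphs to streaming lower bounds, and the constant-size
\emph{blueprints} that yield the ratio $1/2$, are due to Assadi, Jiang, and Xiang
\cite{AJX1,AJX2}. We use the existence of their blueprints as a black box. Their reduction
is stated for semi-streaming algorithms, so in Section~\ref{sec:stream} we prove a version
that keeps track of $t$. The new ingredient is Theorem~\ref{thm:ers}.

\paragraph{Connection to Conditional Results:}
Assadi and Sundaresan \cite{AS} proved a multi-pass lower bound under the hypothesis
$\RS_n(\Theta(n))=n^{\Omega(1)}$. Pratt \cite{Pratt} showed that this hypothesis is
equivalent to its ordered version. Corollary~\ref{cor:rs} proves both.

\section{Our Techniques}\label{sec:techniques}

This section is an informal guide to the proof of Theorem~\ref{thm:ers}.

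Index the groups of matchings by messages $z$ of about $k$ bits. Think of a left vertex as
a state of Alice and of a right vertex as a state of Bob. An edge of group $z$ is a pair
of correlated states. Each state alone should be independent of $z$, so that the matchings
are large. Together the two states should single out $z$, so that the matchings are
induced. We need Alice's state to have $O(k)$ bits.

\paragraph{Where the $\log\log n$ comes from:}
In \cite{FLNRRS} a state consists of $\Theta(k)$ counters, and an edge increments the
counters in a set determined by $z$. To hide $z$, each counter needs range $\poly(k)$, so
a state has $\Theta(k\log k)$ bits. A constant range would suffice if we incremented only
a random sample of $O(\sqrt k)$ of these counters. But many other messages agree with $z$
on such a sample. We therefore let each player \emph{reject} a small fraction of the
messages; these get the label $\bot$. The goal is that every $z'\ne z$ which survives both
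players' tests disagrees with $z$ on almost all of the sample.

All our tests check that a sum of counters is close to its mean. Counters of range about
$R$ let us shrink the sample by a factor of about $R$. So going from $k$ down to $\sqrt k$
still seems to cost $\log k$ bits per counter.

\paragraph{Sharing digits:}
Cut the message into $L$ pieces and give consecutive pieces overlapping windows of one
long string of digits. The increments of later pieces are less significant, so they barely
disturb earlier windows. The increments of earlier pieces are known to Bob whenever $z'$
agrees with $z$ on those pieces. Hence the first piece on which $z'$ differs from $z$ is
tested correctly, at a cost of $O(1)$ digits per counter. This is reminiscent of the digit
expansions of Behrend \cite{Behrend} and of successive decoding in superposition coding
\cite{Cover}. One such stage reduces the sample size from $G\sqrt k$ to
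$\poly(\log G)\sqrt k$, so we need $O(\log^*k)$ stages.

\paragraph{Avoiding a loss in every stage:}
Two losses could accumulate over the stages. The first is the $O(k)$ digits that each
stage uses. We store them on top of digits that earlier stages already use, in the spirit
of catalytic computation \cite{BCKLS}. Stage $i+2$ changes so few digits that stage $i$
does not notice, so two alternating banks suffice.

The second loss is in the quality of the sample. Merging the pieces into one message
requires a code, and a code of constant rate loses a constant fraction of the
disagreement. To avoid this we run many independent units. The cheap counters are used
only to prove an exact statement: \emph{a surviving $z'$ differs from $z$ in one of a few
marked units}. On the marked units we can afford codes of vanishing rate and counters with
digits of their own, and then the losses are summable.

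\section{Preliminaries}

Logarithms are in base $2$. A streaming algorithm produces its output at the end of the
stream, from its memory and its random bits. We do not charge for random bits or time. We
write $\mu(G)$ for the size of a maximum matching of $G$.

\paragraph{Tools from prior work:}
A \emph{proper blueprint} with parameters $C,P$ is a matching between two copies of
$[C]^P$ whose edges are partitioned into sets $E_1,\dots,E_P$, subject to the following
\emph{ban constraint}. If $(a,b)\in E_p$ and $c\in[C]^{P-p+1}$, then the left vertex
$(a_{<p},c)$ and the right vertex $(b_{<p},c)$ are not both matched. The \emph{value} of
the blueprint is its number of edges divided by $C^P$.

\begin{proposition}[\cite{AJX2}]\label{prop:blueprint}
For every $\eta>0$ there is a proper blueprint of value at least $2/3-\eta$.
\end{proposition}

\begin{proposition}[Gilbert--Varshamov bound]\label{prop:gv}
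For $0<\alpha<1$ there are at least $q^{\alpha\ell}/2^\ell$ words in $[q]^\ell$, any two
of which agree in at most $\alpha\ell$ positions.
\end{proposition}

Indeed, choose words greedily; each choice excludes at most $2^\ell q^{(1-\alpha)\ell}$
words.

\paragraph{Registers:}
A \emph{register} of range $R$ on a finite set $F$ is a vector
$\theta\in\{0,\dots,R-1\}^F$. For $P\subseteq F$ write
$\ip{\theta}{P}=\sum_{f\in P}\theta_f$. We say $\theta$ is \emph{$h$-balanced on $P$} if
\[
 \big|\ip{\theta}{P}-|P|(R-1)/2\big|\le R\sqrt{h|P|}.
\]
By Hoeffding's inequality, a uniform register is $h$-balanced on a fixed $P$ with
probability at least $1-2e^{-2h}$. If $\theta$ and $\theta'$ are both $h$-balanced on two
sets $P,P'$ of equal size, then
\begin{equation}\label{eq:balance}
 \ip{\theta'-\theta}{P\setminus P'}-\ip{\theta'-\theta}{P'\setminus P}\le4R\sqrt{h|P|}.
\end{equation}

Suppose that the law of a random variable has $\chi^2$-divergence at most $\epsilon^2$
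from the uniform law. Then the total variation distance is at most $\epsilon$. Using only
its value and fresh randomness, we can therefore make the variable exactly uniform while
changing it with probability at most $\epsilon$. We call this \emph{repairing} it.

For $\beta\in(0,1)$ with $\beta R\ge2$, let
\[
 p(a)=\min\Big\{1,\frac{a+1}{\beta R},\frac{R-1-a}{\beta R}\Big\}
 \qquad(-1\le a\le R-1).
\]
To \emph{$\beta$-push} $\theta$ by $v\in\{-1,0,1\}^F$ means the following, independently
for each $f$. If $v_f=1$, increment $\theta_f$ with probability $p(\theta_f)$. If
$v_f=-1$, decrement it with probability $p(\theta_f-1)$. A coordinate with $v_f=1$ that
does not move \emph{stalls}. Since $p(-1)=p(R-1)=0$, a push never leaves the range.

\begin{lemma}\label{lem:push}
Let $\theta$ be uniform and independent of a random pair $(v,S)$. Suppose that, given $S$,
the coordinates of $v$ are independent with mean vector $\mu_S$. In a $\beta$-push by $v$,
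each coordinate stalls with probability at most $3\beta$. Moreover, for some
$\sigma\in[0,(\beta R)^{-2}]$, the result has $\chi^2$-divergence at most
\[
 \E\exp\big(\sigma\ip{\mu_S}{\mu_{\bar S}}\big)-1
\]
from uniform, where $\bar S$ is an independent copy of $S$.
\end{lemma}

\begin{proof}
At most $2\beta R+2\le3\beta R$ values $a$ have $p(a)<1$. Put $\psi(a)=p(a-1)-p(a)$. For
uniform $a$ we have $\E\psi=0$ and $\sigma:=\E\psi^2\le(\beta R)^{-2}$. Given $v$, the
result has density $\prod_f(1+v_f\psi(\theta_f))$ with respect to the uniform law. Given
only $S$, it therefore has density $\prod_f(1+\mu_{S,f}\psi(\theta_f))$. The second moment
of the overall density is $\E\prod_f(1+\sigma\mu_{S,f}\mu_{\bar S,f})$. All factors are
nonnegative, and $1+s\le e^s$.
\end{proof}

\section{Our Construction of Extended Ruzsa--Szemer\'edi Graphs}

We fix notation in Section~\ref{sec:setup} and state the two main lemmas in
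Section~\ref{sec:schemes}. Section~\ref{sec:graph} derives Theorem~\ref{thm:ers} from
them. Their proofs follow in Sections~\ref{sec:sampler} and~\ref{sec:induction}.

\subsection{Parameters, Messages, and Classes}\label{sec:setup}

Fix a constant $\xi_0\in(0,1/20]$, then a sufficiently large constant $L^*$, and then a
sufficiently large power of two $d$. Define
\[
 L_0=d,\qquad L_{i+1}=\lceil\log^2L_i\rceil,
\]
and let $D$ be the last index with $L_D\ge L^*$. Then $L_D\le2^{\sqrt{L^*}}$ is bounded by
a constant. For $i<D$ we have $\log L_i\le\sqrt{L_{i+1}}$, and $L_i$ exceeds every fixed
power of $L_{i+1}$ that occurs below. Put
\[
 \xi_{i+1}=\xi_i+128/\log L_{i+1}.
\]
Since $\log L_i\ge2\log L_{i+1}$, we have $\xi_i\le2\xi_0\le1/10$ for all $i\le D$.

\paragraph{Messages.}
Let $w_0$ be any integer in $[d^{39},d^{50}]$, and put $w_{i+1}=L_{i+1}^{21}w_i$ and
$k_i=dw_i$. Thus $d^{40}\le k_i\le d^{52}$. A stage-$i$ message is a binary matrix with
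$d$ rows of length $w_i$. We define the set $\mc Z_i$ of stage-$i$ messages by
Proposition~\ref{prop:gv}.

Let $\mc Z_0$ be a set of at least $2^{\xi_0k_0-d}$ matrices, any two of which agree on at
most $\xi_0d$ rows. Given $\mc Z_i$, write $L=L_{i+1}$ and $m=L^{20}$. Choose a code in
$\mc Z_i^{\,m}$ with distance at least $m/L$ and size at least $|\mc Z_i|^{(1-2/L)m}$. A
message in $\mc Z_{i+1}$ is an array $z=(z_{j,t})_{j\in[m],t\in[L]}$ in which
$(z_{1,t},\dots,z_{m,t})$ is a codeword for each $t$. We call $j$ the \emph{unit} and $t$
the \emph{time}. We view $z$ as a matrix with $d$ rows by placing the $z_{j,t}$ side by
side. Since $\sum_{i\le D}2/L_i\le1/2$,
\begin{equation}\label{eq:rate}
 \log|\mc Z_i|\ge\xi_0k_i/4\qquad\text{for all }i\le D.
\end{equation}

\paragraph{Features.}
For $\beta\in(0,1)$ let $Q_\beta=\lceil4^{1/\beta}\rceil$. Proposition~\ref{prop:gv} gives
an encoding $\{0,1\}^{w_i}\to[Q_\beta]^{w_i}$ under which distinct rows agree in at most
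$\beta w_i$ positions. Encode every row of a message $z$, and record the result as a set
of \emph{features}
\[
 \phi_\beta(z)\subseteq[d]\times[w_i]\times[Q_\beta],\qquad|\phi_\beta(z)|=k_i.
\]
We reserve $\beta_0=1/100$ and $Q_0=Q_{\beta_0}$.

\paragraph{Classes.}
A \emph{class} is a set of rows from a family $\mc S_i$. Let $\mc S_0=\{[d]\}$ and
$\gamma_0=1$. For $i\ge1$ let $\gamma_i=\gamma$, where $1/\gamma$ is a power of two in
$[\log^4d,2\log^4d]$. Take
\[
 N_i=\lceil\exp(L_i^{23}/\gamma)\rceil
\]
partitions of $[d]$ into parts of size $\gamma d$, such that parts of different partitions
share at most $(1+d^{-1/4})\gamma^2d$ rows. Independent random partitions work: a given
pair of parts fails with probability at most $\exp(-2\gamma^4\sqrt d)$ by Hoeffding's
inequality, and $\log N_i=\poly(\log d)$. Let $\mc S_i$ consist of all their parts. Every
row lies in exactly a $\gamma_i$ fraction of the classes.

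\begin{observation}\label{obs:overlap}
Let $S,\bar S$ be independent and uniform in $\mc S_i$, and let
$\omega=|S\cap\bar S|/(\gamma_i^2d)$. For $0\le s\le L_i^{22}$,
\[
 \E\exp\big(s(\omega-1)\big)\le1+d^{-1/5}.
\]
\end{observation}

\begin{proof}
For $i=0$ we have $\omega=1$. For $i\ge1$, the two classes come from the same partition
with probability $1/N_i$. So the expectation is at most
$\exp(sd^{-1/4})+e^{s/\gamma}/N_i$. Here $s\le\poly(\log d)$, and the second term is at
most $e^{-1/\gamma}$.
\end{proof}

\paragraph{A convention.}
When we say that a count is \emph{concentrated}, it is a sum of indicators that are
independent given the classes involved. Its mean is at most some $A\ge d^{18}$, and we
allow a deviation of at least $A/d^2$. By Chebyshev's inequality, each such bound fails
with probability at most $d^{-14}$.

\subsection{Schemes and Samplers}\label{sec:schemes}

In the objects below, Alice has a state $x$ that is uniform in a finite set $\mc X$. It
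consists of two \emph{banks} of $6Q_0k_i$ bits each, and a remainder. Bob has a state $y$
with a fixed law, whose size we do not restrict. Each player has a rule that, given that
player's state, \emph{accepts} or \emph{rejects} each message in $\mc Z_i$. The
\emph{cost} is $(\log|\mc X|)/k_i$.

A state $\tilde x$ is \emph{near} $x$ if it has the same remainder, and differs from $x$
in at most $L_i^{16}\sqrt{k_i}$ bits of the first bank and at most $L_i\sqrt{k_i}$ bits of
the second. Given $(x,y)$, a message $z'\ne z$ is a \emph{rival} of $z$ if Bob accepts
both $z$ and $z'$ in state $y$, and Alice accepts both in some state near $x$.

\begin{definition}[Scheme]\label{def:scheme}
A \emph{stage-$i$ scheme} consists of states and rules as above and, for every
$z\in\mc Z_i$, a joint law of $(x,y,S)$. Under this law $x$ and $y$ have their fixed
marginals, and $S$ is uniform in $\mc S_i$ and independent of $x$. For every $z$ we
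require:
\begin{enumerate}[label=(S\arabic*)]
\item each player rejects $z$ with probability at most $1/L_i$;
\item with probability at least $1-1/L_i$, every rival of $z$ agrees with $z$ on at most
$\xi_i|S|$ rows of $S$.
\end{enumerate}
\end{definition}

\begin{definition}[Sampler]\label{def:sampler}
A \emph{stage-$i$ $\beta$-sampler of width $u$} is defined in the same way, with a joint
law of $(x,y,S,U)$. Given $S$, the set $U$ contains each feature of $\phi_\beta(z)$ in the
rows of $S$ independently with probability $u/(\gamma_ik_i)$. The pair $(S,U)$ is
independent of $x$. For every $z$ we require:
\begin{enumerate}[label=(T\arabic*)]
\item each player rejects $z$ with probability at most $2/L_i$;
\item with probability at least $1-2/L_i$, we have $|U|\le(1+\beta)u$ and every rival $z'$
of $z$ satisfies $|U\setminus\phi_\beta(z')|\ge(1-\xi_i-5\beta)u$.
\end{enumerate}
\end{definition}

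We write the width as $u=G\sqrt{k_i}$. Let $\mu_S=\E[\one_U\mid S]$, and let
$\bar\mu=\E\mu_S=(u/k_i)\one_{\phi_\beta(z)}$. With $\omega$ as in
Observation~\ref{obs:overlap}, counting rows gives
\begin{equation}\label{eq:means}
 \ip{\mu_S}{\mu_{\bar S}}=G^2\omega
 \qquad\text{and}\qquad
 \ip{\mu_S-\bar\mu}{\mu_{\bar S}-\bar\mu}=G^2(\omega-1).
\end{equation}

\begin{lemma}[From schemes to samplers]\label{lem:sampler}
Let $1/L_i\le\beta\le1/100$. A stage-$i$ scheme of cost $c$ yields a stage-$i$
$\beta$-sampler with $L_i^{15}/2\le G\le L_i^{15}$ and cost at most
$c+52\gamma_iQ_\beta\log d$.
\end{lemma}

\begin{lemma}[Schemes of constant cost]\label{lem:main}
For every $i\le D$ there is a stage-$i$ scheme whose cost is bounded by an absolute
constant.
\end{lemma}

\subsection{The Graph via Lemmas~\ref{lem:sampler} and~\ref{lem:main}}\label{sec:graph}

\begin{proof}[Proof of Theorem~\ref{thm:ers}]
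Fix $C$ and a small $\eta>0$. We first construct the matchings $M^z_{a,b}$ for $a\ne b$
only, each covering a $1/C-\eta$ fraction of a side. Let $\epsilon=\eta/(20C)$,
$\xi_0=\epsilon/4$, and $\beta=\epsilon/12$, and take $L^*\ge10/\epsilon$. The two lemmas
give a stage-$D$ $\beta$-sampler of cost $O(1)$ and width $u=G\sqrt k$, where $k=k_D$ and
$G=O(1)$. Write $\phi=\phi_\beta$. On the event in (T2), every rival $z'$ satisfies
\begin{equation}\label{eq:small}
 |U\cap\phi(z')|\le(\xi_D+6\beta)u\le\epsilon u.
\end{equation}

\paragraph{Step 1: Labels.}
Let $R=\lceil2G/(\beta\epsilon)\rceil$, and let $J\ge1/\epsilon$ be a constant multiple of
$C$. Add to each player's state a uniform register $\theta$ of range $R$ on the features,
and a uniform $s\in\{0,\dots,J-1\}$. Alice's enlarged state space $\mc X^+$ still has size
$2^{O(k)}$. The \emph{phase} of a message $z$ at a state is
\[
 \ip{\theta}{\phi(z)}/u+s/J\pmod1.
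\]
Its label $\lambda_z$ is $\bot$ if the player rejects $z$, or if the phase is within
$\epsilon$ of a multiple of $1/C$. Otherwise the label is the $a\in[C]$ for which the
phase lies in $((a-1)/C,a/C)$. Because of $s$, each label in $[C]$ has probability at most
$1/C$, and the phase is within $\epsilon$ of a multiple of $1/C$ with probability at most
$3C\epsilon$.

\paragraph{Step 2: Couplings.}
Fix $z\in\mc Z_D$ and $\Delta\in[C-1]$. Call a pair of states \emph{$(z,\Delta)$-good} if
two conditions hold. First, neither $z$-label is $\bot$, and Alice's exceeds Bob's by
$\Delta$ modulo $C$. Second, for every $z'\ne z$, the two $z'$-labels are equal or one of
them is $\bot$.

Draw $(x,y,S,U)$ from the sampler. Keep each element of $U$ with probability $\Delta/C$ to
obtain $U'$. Give the players the same $s$ and give Bob a uniform register. Obtain Alice's
register by $\beta$-pushing Bob's by $\one_{U'}$ and repairing it. By
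Lemma~\ref{lem:push}, equation~\eqref{eq:means}, and Observation~\ref{obs:overlap}, the
divergence before the repair is at most $e^{\epsilon^2/4}(1+d^{-1/5})-1\le\epsilon^2$.
Since $(S,U)$ is independent of $x$, both enlarged states have the required marginals.

Suppose that the repair changes nothing, both players accept $z$, and the event in (T2)
holds. The number of increments is concentrated, so it is within $5\beta u\le\epsilon u$
of $\Delta u/C$. Hence the two phases of $z$ differ by $\Delta/C\pm\epsilon$. If both
players accept $z'\ne z$, then $z'$ is a rival, and its two phases differ by at most
$\epsilon$ by \eqref{eq:small}. So the pair is good unless a phase of $z$ is within
$\epsilon$ of a multiple of $1/C$. Altogether it is good with probability at least
\[
 1-\epsilon-6/L_D-6C\epsilon-o(1)\ge1-0.4\eta.
\]

\paragraph{Step 3: Vertices and matchings.}
Let $T=k^2$ and $n_0=T|\mc X^+|$. The left side consists of $T$ copies of each state of
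Alice. The right side consists of $n_0$ independent samples of Bob's state. For each
$(z,\Delta)$, every right vertex independently picks a state of Alice from the conditional
law in Step~2.

By Chernoff's bound and a union bound over $2^{O(k)}$ events, there is an outcome in which
the following holds for all $(z,\Delta)$. At least $(1-\eta/2)n_0$ picks give good pairs,
and no state is picked more than $(1+\eta/2)T$ times. Keep at most $T$ good picks per state
and assign them to distinct copies. This gives a matching of at least $(1-\eta)n_0$ good
pairs. Split it according to the $z$-label $a$ of the left endpoint. Each part has at most
$n_0/C$ edges, so each has at least $(1/C-\eta)n_0$. These parts are the matchings
$M^z_{a,a-\Delta}$.

Properties (E1) and (E2) hold by the definition of a good pair. An edge of group $z$ has
two different $z$-labels in $[C]$, so by (E2) it belongs to no other group.

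\paragraph{Step 4: Equal labels and all sizes.}
Apply Steps 1--3 with the $2C$ labels $[C]\times\{0,1\}$ and $\eta=\alpha/(4C)$. Forget
the second coordinate of the labels, and put
\[
 M^z_{a,b}=M^z_{(a,0),(b,1)}\cup M^z_{(a,1),(b,0)}\qquad\text{for all }a,b\in[C].
\]
After trimming the matchings to a common size, this is an ERS graph with
$r\ge(1-\alpha/2)n_0/C$. It has $n_0\le2^{Kk}$ for a constant $K$, and
$t\ge2^{\xi_0k/4}$ by \eqref{eq:rate}.

Given a large $n$, choose $d$ with $d\le(\log n)^{1/45}<2d$, and the largest $w_0$ for
which $Kk\le(\log n)/2$. Since $d\le k/w_0\le d^2$, this $w_0$ lies in the allowed range
and $k=\Theta(\log n)$. Take $\lfloor n/n_0\rfloor$ disjoint copies of the graph and pad
with isolated vertices. As $n_0\le\sqrt n$, the theorem follows.
\end{proof}

\subsection{From Schemes to Samplers}\label{sec:sampler}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
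We drop the index $i$ and write $\phi=\phi_\beta$. Put
\[
 \Lambda=\lfloor\gamma\sqrt k/L^{15}\rfloor,\qquad
 R=\lceil\Lambda/\beta\rceil,\qquad
 h=2L^{23}/\gamma,\qquad
 u=\frac{\gamma k}{\Lambda+1}.
\]
Then $\Lambda\ge1$, and $G=u/\sqrt k$ lies in the claimed range.

Give each player a uniform register of range $R$ with $\gamma kQ_\beta$ coordinates.
Alice's register goes into her remainder. Since $R\le k\le d^{52}$, the cost is as
claimed. For each class, fix a bijection between the coordinates and the features in the
rows of that class. A player accepts $z$ if the scheme accepts it and, for \emph{every}
class, the register is $h$-balanced on the features of $\phi(z)$ in that class. As
$2e^{-2h}|\mc S|\le1/L$, property (T1) holds.

To define the joint law, draw $(x,y,S)$ from the scheme. Let $P$ be the set of $\gamma k$
features of $\phi(z)$ in the rows of $S$, and put each of them in $U$ with probability
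$1/(\Lambda+1)$. Alice's register $\theta$ is fresh and uniform, so her state is
independent of $(S,U)$. Bob's register $\theta'$ equals $\theta$ outside $P$. On $P$ it is
obtained as follows.
\begin{itemize}
\item A coordinate in $U$ drops by $\Lambda$ if its value is at least $\Lambda$.
\item A coordinate in $P\setminus U$ with value $a$ rises by one with probability
$\nu(a)/\Lambda$, where $\nu(a)$ is the number of integers $a'\in[\Lambda,R-1]$ with
$a<a'\le a+\Lambda$.
\end{itemize}
A uniform coordinate in $P$ crosses the gap between $a$ and $a+1$ with probability
$\nu(a)/(R(\Lambda+1))$ in each direction. Hence $\theta'$ is exactly uniform given
$(y,S)$. Also $\nu(a)=\Lambda$ for all but at most $2\Lambda\le2\beta R$ values. By
concentration, at most $3\beta\gamma k$ coordinates of $P\setminus U$ fail to rise, and
$|U|\le(1+\beta)u$.

Assume these two bounds and the event in (S2). Let $z'$ be a rival and let
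$W=P\setminus\phi(z')$. Since $z'$ is also a rival in the scheme,
$|W|\ge(1-\xi-\beta)\gamma k$. Now \eqref{eq:balance} gives
\[
 |W|-3\beta\gamma k-(\Lambda+1)|W\cap U|
 \le\ip{\theta'-\theta}{W}
 \le4R\sqrt{2kL^{23}}
 \le\frac{12\gamma k}{\beta L^{3.5}}\le\beta\gamma k.
\]
Therefore $|W\cap U|\ge(1-\xi-5\beta)u$, which proves (T2).
\end{proof}

\subsection{Schemes of Constant Cost}\label{sec:induction}

We prove Lemma~\ref{lem:main} by induction on $i$. At stage $0$, Alice's state consists of
two uniform banks, Bob's state is trivial, and both accept everything. Property (S2) holds
by the choice of $\mc Z_0$, and the cost is $c_0=12Q_0$.

Now suppose that we have a stage-$i$ scheme of cost $c_i$, where $i<D$. Write $k=k_i$,
$L=L_{i+1}$, and $m=L^{20}$, so that $k_{i+1}=mLk$. We call a probability
\emph{negligible} if it is at most $\poly(L)\cdot(1/L_i+d^{-1/10}+e^{-L})$. By the choice
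of $L^*$ and $d$, all negligible probabilities below add up to less than $L^{-2}$. The new
scheme has two parts, and a player accepts a message if it passes the tests of both.

\paragraph{Part 1: Marking a few units.}
We use a stage-$i$ $\beta_0$-sampler $\mc A$ of width $u=G\sqrt k$, and write
$\phi=\phi_{\beta_0}$. For $i\ge1$ it comes from Lemma~\ref{lem:sampler}. For $i=0$ we use
the stage-$0$ scheme itself with $U=\phi(z)$ and $u=k$; then the inequality in (T2) holds
for all $z'\ne z$. In both cases $\mc A$ has cost $c_i+O(1/L)$, and $G\le L_i^{26}$.

Let $R=64^\rho$ be the least power of $64$ with $R\ge GL^6$. Then $\rho\le5\sqrt L$. There
are $Q_0k$ features, so we may read a bank of $\mc A$ as an array holding one base-$64$
digit per feature.

For each unit, independently, Bob's state contains independent states $y_1,\dots,y_L$ of
$\mc A$, uniform digit arrays $a_{1-\rho},\dots,a_0$, and a random seed. Alice's state for
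that unit is produced by Algorithm~1. The seed drives all of its random choices, so Bob
can run it on any message.

\begin{whitetbox}
\textbf{Algorithm 1:} Generating Alice's state in unit $j$ from $z_{j,1},\dots,z_{j,L}$.

\smallskip
For $t=1$ to $L$:
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item Draw $(x_t,U_t)$ from the law of $\mc A$ for $z_{j,t}$, conditioned on $y_t$. Let
$a_t$ denote the first bank of $x_t$.
\item Let $\theta_{j,t}$ be the register of range $R$ whose digits are currently
$a_{t-\rho},\dots,a_{t-1}$, with $a_{t-1}$ least significant.
\item $\beta_0$-push this register by $\one_{U_t}$, repair it, and write the result back
into $a_{t-\rho},\dots,a_{t-1}$.
\end{enumerate}
Give Alice the final contents of $a_{1-\rho},\dots,a_0$ and $x_1,\dots,x_L$.
\end{whitetbox}

Line~3 overwrites the first banks of earlier states. The symbol $\theta_{j,t}$ always
denotes the value before the push. Unit $j$ is \emph{marked} if one of its repairs changes
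something in the run on the true message $z$.

\begin{claim}\label{cl:uniform}
For every input, $\theta_{j,t}$ is uniform and independent of $U_t$, and Alice's final
state is uniform. With probability at least $1-L^{-2}$, at most $L^{18}$ units are marked.
\end{claim}

\begin{proof}
Suppose that $(a_{1-\rho},\dots,a_0,x_1,\dots,x_{t-1})$ is uniform before time $t$. This
tuple is independent of $(x_t,U_t)$, and $x_t$ is uniform and independent of $U_t$. So
$\theta_{j,t}$, the set $U_t$, and the rest of the current state are mutually independent.
After the repair, the register is again uniform and independent of the rest. This proves
the first statement by induction.

We have $G^2/(\beta_0R)^2\le10^4L^{-12}$. By Lemma~\ref{lem:push},
equation~\eqref{eq:means}, and Observation~\ref{obs:overlap}, the divergence before a
repair is at most $\exp(10^4L^{-12})(1+d^{-1/5})-1\le L^{-10}$. So the expected number of
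marked units is at most $mL\cdot L^{-5}=L^{16}$, and Markov's inequality applies.
\end{proof}

The tests of Part~1 on a message $z$ are as follows. Each player applies the rule of
$\mc A$ to every $z_{j,t}$, using the corresponding state. In addition, Bob runs
Algorithm~1 on $z$. For each $t$, he checks that the concatenated register
$(\theta_{j,t})_{j\in[m]}$ is $L$-balanced on the disjoint union of the sets
$\phi(z_{j,t})$. Alice makes the same check on the register formed by the same digit
positions in her own state. By Claim~\ref{cl:uniform}, a fixed message fails these tests
with negligible probability.

The banks swap roles. The new \emph{second} bank is the union of the first banks of the
$mL$ states of $\mc A$, and the new \emph{first} bank is the union of their second banks.
Everything else, including all of Part~2, belongs to the remainder.

\begin{claim}\label{cl:marked}
Except with negligible probability, every rival of $z$ differs from $z$ in a marked unit.
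\end{claim}

\begin{proof}
Consider the run on $z$. Except with negligible probability, the following statements hold
for every unit and time.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The event in (T2) holds.
\item At most $4\beta_0u$ coordinates stall.
\item For $1\le s<\rho$, at most $2u/64^s+u/(100\rho)$ coordinates in $U_t$ have their
last $s$ digits in $\theta_{j,t}$ all equal to $63$.
\end{enumerate}
The counts in (ii) and (iii) are concentrated by Claim~\ref{cl:uniform}.

Suppose that $z'$ is a rival, with witness $\tilde x$, and that it agrees with $z$ in all
marked units. Let $t$ be the first time at which the two messages differ. Bob computes the
same registers $\theta_{j,t}$ for both, because these depend only on earlier times. Let
$\tilde\theta_j$ be the register that Alice reads from $\tilde x$ for unit $j$ and time
$t$. Write $P_j=\phi(z_{j,t})$ and $P_j'=\phi(z'_{j,t})$. By \eqref{eq:balance},
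\begin{equation}\label{eq:upper}
 \sum_{j=1}^m\Big(\ip{\tilde\theta_j-\theta_{j,t}}{P_j\setminus P_j'}
   -\ip{\tilde\theta_j-\theta_{j,t}}{P_j'\setminus P_j}\Big)
 \le4R\sqrt{Lmk}=4L^{10.5}R\sqrt k.
\end{equation}
Units with $z_{j,t}=z'_{j,t}$ contribute zero. By the code defining $\mc Z_{i+1}$, there
are at least $m/L=L^{19}$ other units, and they are unmarked. Fix one of them.

We first show that
\begin{equation}\label{eq:missed}
 |U_t\setminus P_j'|\ge(1-\xi_i-5\beta_0)u.
\end{equation}
For $i=0$ this holds unconditionally. For $i\ge1$, it is enough to show that the copy of
$x_t$ inside $\tilde x$ is near the state drawn in Line~1, since then $z'_{j,t}$ is a
rival of $z_{j,t}$ in $\mc A$. At most $\rho$ pushes touch its first bank, and each
changes at most $12u$ of its bits. Passing to $\tilde x$ changes at most
$L\sqrt{k_{i+1}}=L^{11.5}\sqrt k$ more. As $u\le L_i^{15}\sqrt k$, the total is at most
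$L_i^{16}\sqrt k$. Its second bank changes in at most
$L^{16}\sqrt{k_{i+1}}=L^{26.5}\sqrt k\le L_i\sqrt k$ bits. This proves \eqref{eq:missed}.

Three things make $\tilde\theta_j$ differ from $\theta_{j,t}$. The first is the push at
time $t$. By \eqref{eq:missed} and (ii), it contributes at least
$(1-\xi_i-9\beta_0)u\ge0.8u$ to the sum in \eqref{eq:upper}.

The second is the pushes at times $t+s$ with $1\le s<\rho$. An increment at such a time
affects our register only if it carries through the last $s$ digits. In that case it adds
exactly one, because a push never overflows. By (iii), there are at most $0.1u$ such
increments in total.

The third is the passage to $\tilde x$. Over all units together, it flips at most
$L^{11.5}\sqrt k$ relevant bits, and each flip changes the sum by less than $R$.

Finally, $R\le64GL^6$ gives $u\ge R\sqrt k/(64L^6)$. So the left side of \eqref{eq:upper}
is at least
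\[
 0.7L^{19}u-L^{11.5}R\sqrt k\ge\big(L^{13}/100-L^{11.5}\big)R\sqrt k,
\]
which contradicts \eqref{eq:upper}.
\end{proof}

\paragraph{Part 2: From the marked units to a class.}
Let $\beta=8/\log L$, so that $Q_\beta=\lceil L^{1/4}\rceil$. Let $\mc B$ be the stage-$i$
$\beta$-sampler from Lemma~\ref{lem:sampler}. From now on $\phi=\phi_\beta$, the width of
$\mc B$ is $u=G\sqrt k$, and $R=\lfloor G/L\rfloor$.

There is a \emph{slot} $(s,t)$ for every $s\in[L^{18}]$ and $t\in[L]$. For each slot, each
player holds an independent state of $\mc B$ and two uniform registers of range $R$ on the
features. Alice's are $\theta^1_A,\theta^2_A$, and Bob's are $\theta^1_B,\theta^2_B$. The
tests do not use the marks. In slot $(s,t)$, a player checks \emph{for every} $j\in[m]$
that $\mc B$ accepts $z_{j,t}$ and that both registers are $L$-balanced on
$\phi(z_{j,t})$. There are $\poly(L)$ tests, so a fixed message fails with negligible
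probability. Together with Part~1, this proves (S1).

We now define the joint law for $z$, given the outcome of Part~1. List units
$j(1),\dots,j(L^{18})$, including all marked units if there are at most $L^{18}$ of them.
Draw a fresh uniform class $S^+\in\mc S_{i+1}$; this is the class of the new scheme. In
each slot $(s,t)$, with $P=\phi(z_{j(s),t})$, do the following independently.
\begin{enumerate}
\item Draw the two states and the set $U$ from the law of $\mc B$ for $z_{j(s),t}$.
\item Let $W$ contain each element of $P$ independently with probability $u/k$.
\item Let $V$ contain each element of $P$ in the rows of $S^+$ independently with
probability $u/(\gamma k)$. This is at most $1$ because $G\le d^{15}$ and
$\sqrt k\ge d^{20}$.
\item Draw $\theta^1_B$ uniformly, and $\beta$-push it by $\one_U-\one_W$ to obtain
$\theta^1_A$.
\item Draw $\theta^2_A$ uniformly, and $\beta$-push it by $\one_W-\one_V$ to obtain
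$\theta^2_B$.
\end{enumerate}
Then repair each $\theta^1_A$ separately, and repair the tuple of all $\theta^2_B$
jointly. These repairs refer to the laws conditioned on the outcome of Part~1.

\begin{claim}\label{cl:marginals}
Both states have their fixed marginals, and $S^+$ is independent of Alice's state. The
repairs in Part~2 change something with negligible probability.
\end{claim}

\begin{proof}
Condition on Part~1. The register $\theta^1_A$ of a slot is generated from $\theta^1_B$,
$U$, and $W$. It is therefore independent of $S^+$ and of all of Alice's other data in
Part~2; here we use that $U$ is independent of her state of $\mc B$. The tuple of all
$\theta^2_B$ is generated from the $\theta^2_A$, the sets $W$, and the sets $V$. It is
independent of Bob's states of $\mc B$ and of the $\theta^1_B$. So after the repairs,
Alice's data in Part~2 is uniform and independent of $S^+$, and Bob's data has its fixed
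law. This holds for every outcome of Part~1, which proves the first statement.

We have $G^2/(\beta R)^2\le4L^2/\beta^2\le L^3$. Apply Lemma~\ref{lem:push}, the second
identity in \eqref{eq:means}, and Observation~\ref{obs:overlap} for $\mc S_i$. They show
that each $\theta^1_A$ has divergence at most $d^{-1/5}$.

Next regard the $L^{19}$ registers $\theta^2_B$ as a single register. Given $S^+$, the
coordinates of its push are independent. The calculation behind \eqref{eq:means} shows
that the inner product of two conditional means is $L^{19}G^2(\omega-1)$, where $\omega$
now refers to $\mc S_{i+1}$. Since $L^{19}\cdot L^3=L^{22}$,
Observation~\ref{obs:overlap} again bounds the divergence by $d^{-1/5}$.
\end{proof}

\begin{claim}\label{cl:class}
Except with negligible probability, every rival of $z$ that differs from $z$ in a listed
unit agrees with $z$ on at most $\xi_{i+1}|S^+|$ rows of $S^+$.
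\end{claim}

\begin{proof}
Except with negligible probability, no repair in Part~2 changes anything, and the
following statements hold in every slot. The event in (T2) holds. At most $4\beta u$
coordinates stall in each push. Each row contains at most $(1+\beta)u/|S^+|$ elements of
$V$; these counts are concentrated because $u/|S^+|\ge d^{18}$.

Let $z'$ be a rival with $z'_{j(s),t}\ne z_{j(s),t}$, and consider the slot $(s,t)$. Put
$Z=P\setminus\phi(z'_{j(s),t})$. Both messages pass all tests of this slot, so (T2) gives
\[
 |U\cap Z|\ge(1-\xi_i-5\beta)u.
\]
Only coordinates in $P$ are pushed. Hence \eqref{eq:balance}, applied to the first pair of
registers, gives
\[
 |U\cap Z|-|W\cap Z|-4\beta u\le\ip{\theta^1_A-\theta^1_B}{Z}
 \le4R\sqrt{Lk}\le4u/\sqrt L\le\beta u.
\]
In the same way, the second pair gives $|W\cap Z|-|V\cap Z|\le5\beta u$. Therefore
$|V\cap Z|\ge(1-\xi_i-15\beta)u$.

Every element of $V\cap Z$ lies in a row of $S^+$ on which $z$ and $z'$ differ. So these
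rows make up at least a fraction
\[
 \frac{1-\xi_i-15\beta}{1+\beta}\ge1-\xi_i-16\beta=1-\xi_{i+1}
\]
of $S^+$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We have verified (S1), and Claim~\ref{cl:marginals} gives the required marginals and
independence. By Claims~\ref{cl:uniform}, \ref{cl:marked}, and~\ref{cl:class}, the event
in (S2) fails with probability at most $2L^{-2}\le1/L$.

It remains to bound the cost, which is measured relative to $k_{i+1}=L^{21}k$. The states
of $\mc A$ cost $c_i+O(1/L)$. The $\rho$ initial digit arrays of all units cost
$6Q_0\rho/L=O(L^{-1/2})$.

A state of $\mc B$ has at most $(c_i+O(L^{3/4}))k$ bits, since $\gamma_i\log d\le\sqrt L$
both for $i=0$ and for $i\ge1$. The two registers of a slot have
$2Q_\beta k\log R=O(L^{3/4})k$ bits, since $\log R\le15\log L_i\le15\sqrt L$. There are
$L^{19}$ slots, so Part~2 costs $(c_i+O(L^{3/4}))/L^2$. In total,
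\[
 c_{i+1}\le\big(1+L_{i+1}^{-2}\big)c_i+O\big(L_{i+1}^{-1/2}\big),
\]
with an absolute constant in the $O(\cdot)$. Since $\sum_{i\le D}L_i^{-1/2}\le1$, all the
$c_i$ are bounded by an absolute constant.
\end{proof}

\section{The Streaming Lower Bound}\label{sec:stream}

We now prove Theorem~\ref{thm:stream}. The hard distribution follows the blueprint
expansion of \cite{AJX1}. We include the whole argument in order to obtain its dependence
on $t$.

\subsection{The Hard Distribution}

Assume that $\epsilon<1/2$, and let $\eta=\epsilon/12$. By
Proposition~\ref{prop:blueprint}, fix a proper blueprint $E_1,\dots,E_P$ over $[C]$ with
value at least $2/3-\eta$. By Theorem~\ref{thm:ers} with $\alpha=\eta/P$, fix a
$(C,r,t)$-ERS graph with sides $X,Y$ of size $\lfloor(n/4)^{1/P}\rfloor$ and
$t=n^{\Omega_\epsilon(1)}$. Our graph has the vertex sets $X^P$ and $Y^P$, each of size
$N=\Theta(n)$, and some pendant vertices. Isolated vertices bring the total to $n$.

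Draw $I=(I_1,\dots,I_P)$ uniformly from $[t]^P$. For $p\in[P]$, let
\[
 B_p=\bigcup_{(a,b)\in E_p}\ \ \bigcup_{j\in[t]^P:\ j_{<p}=I_{<p}}
     M^{j_1}_{a_1,b_1}\times\dots\times M^{j_P}_{a_P,b_P},
\]
where a tuple of edges is read as an edge between $X^P$ and $Y^P$. Such an edge determines
$j$, $a$, and $b$, so the sets $B_p$ are disjoint. An edge of $B_p$ is \emph{special} if
$j_q=I_q$ for some $q\ge p$. A vertex $v$ is \emph{inner} if
$(\lambda_{I_1}(v_1),\dots,\lambda_{I_P}(v_P))$ lies in $[C]^P$ and is a matched vertex on
the corresponding side of the blueprint.

The stream has $P+1$ parts. For $p\le P$, part $p$ contains each edge of $B_p$
independently with probability $1-\eta$, in a fixed order. The last part joins every
non-inner vertex of $X^P$ and $Y^P$ to a pendant vertex of its own. Let $H$ be the
resulting bipartite graph.

\begin{claim}\label{cl:special}
With probability $1-o(1)$, every $(1/2+\epsilon)$-approximate maximum matching of $H$
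contains at least $\epsilon N$ special edges.
\end{claim}

\begin{proof}
Take a non-special edge of $B_p$ that comes from $(a,b)\in E_p$, and suppose that no label
of its endpoints under $I$ is $\bot$. By (E1) and (E2), the two label vectors are
$(a_{<p},c)$ and $(b_{<p},c)$ for a common $c$. By the ban constraint, the endpoints are
not both inner. Thus every non-special edge of $H$ touches a non-inner vertex of $X^P$ or
$Y^P$. Let $w$ be the number of these vertices. A matching has at most $w$ non-special
edges.

The edges with $j=I$ form a matching on inner vertices, of size at least
$(2/3-\eta)(1-\eta/P)^PN\ge(2/3-2\eta)N$. Hence $w\le(2/3+4\eta)N$. With probability
$1-o(1)$, at least $(2/3-4\eta)N$ of these edges appear in $H$. Adding the pendant edges
gives $\mu(H)\ge w+(2/3-4\eta)N$. So the number of special edges in a
$(1/2+\epsilon)$-approximation is at least
\[
 (\tfrac12+\epsilon)(\tfrac23-4\eta)N-(\tfrac12-\epsilon)(\tfrac23+4\eta)N
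 =(\tfrac43\epsilon-4\eta)N=\epsilon N.\qedhere
\]
\end{proof}

\subsection{Memory Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Consider an algorithm with $s$ bits of memory. Fix its random bits so that it succeeds
with probability at least $2/3$ on the distribution above. By Claim~\ref{cl:special},
there is $p\in[P]$ for which the following event $\mc E$ has probability at least
$1/(2P)$: the output contains at least $\epsilon N/P$ special edges of $B_p$, and all of
them appear in $H$.

Let $\kappa=(\kappa_e)_{e\in B_p}$ indicate which edges appear, and let $F\subseteq B_p$
be the set of special edges. Let $\Pi$ be the memory after part $p$, and let $O$ be the
output. We write $\mathbb I$ for mutual information.

Given $I$ and $\Pi$, the output is independent of $\kappa$. Given $I_{<p}$, the indices
$I_{\ge p}$ are independent of $(\kappa,\Pi)$, and each edge of $B_p$ is special with
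probability at most $P/t$. Fix a value of $I_{<p}$ and order $B_p$. The bits $\kappa_e$
are independent, so the chain rule gives, for every fixed $F$,
\[
 \mathbb I(\kappa_F;\Pi)\le\sum_{e\in F}\mathbb I(\kappa_e;\Pi\mid\kappa_{<e}).
\]
Over all of $B_p$, the terms on the right sum to $\mathbb I(\kappa;\Pi)\le s$. Averaging
over $I$ yields
\begin{equation}\label{eq:info}
 \mathbb I(\kappa_F;O\mid I)\le\mathbb I(\kappa_F;\Pi\mid I)\le Ps/t.
\end{equation}

If $\kappa_F$ and $O$ were independent given $I$, the event $\mc E$ would have probability
at most $(1-\eta)^{\epsilon N/P}\le2^{-\eta\epsilon N/P}$. The data processing inequality
for relative entropy, applied to the indicator of $\mc E$, therefore gives
\[
 \mathbb I(\kappa_F;O\mid I)\ge\frac1{2P}\cdot\frac{\eta\epsilon N}{P}-1.
\]
Comparing with \eqref{eq:info}, we obtain
$s=\Omega_\epsilon(tN)=n^{1+\Omega_\epsilon(1)}$.
\end{proof}

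\end{document}
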